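\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\IGr}{IGr}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
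\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bE}{\mathbf E}

\begin{document}

\title[Braid group orbits of full exceptional sequences]{Braid group orbits of full exceptional sequences on marked surfaces and homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{braid group action, exceptional sequence, Fukaya category, flag variety, isotropic Grassmannian, spherical object.}

\begin{abstract}
We determine all marked surfaces for which the braid group acts transitively on full exceptional sequences in the Fukaya category, answering a question of Chang, Haiden and Schroll.
We then show that the transitivity conjecture of Bondal--Polishchuk fails for flag varieties, toric Fano varieties and rational homogeneous varieties of Picard rank one, with infinitely many orbits even modulo autoequivalences.
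The new sequences come from local systems on triangulated three-manifolds.
We also give Fano counterexamples in every dimension at least five.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Full exceptional sequences were first found on projective spaces~\cite{Be}, and then on Grassmannians, flag varieties and quadrics~\cite{Ka}.
From one such sequence of length $n$ one obtains others by mutation, and mutations satisfy the relations of the braid group $\mathfrak B_n$.
Bondal and Polishchuk~\cite{BP} predicted that this accounts for all of them.

\begin{conjecture}[Bondal--Polishchuk]\label{conj}
Any two full exceptional sequences in an Ext-finite triangulated category are related by mutations and shifts.
\end{conjecture}

We identify sequences which differ by shifts of their members, so the conjecture says that $\mathfrak B_n$ has a single orbit.
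Autoequivalences commute with mutations.
By an \emph{orbit modulo autoequivalences} we mean an orbit of the product of the two groups.

The conjecture holds for del Pezzo surfaces~\cite{KO}, for Fano threefolds of Picard rank one~\cite{NV}, and for Fukaya categories of marked surfaces of genus zero~\cite{CS}.
It was disproved by Chang, Haiden and Schroll~\cite{CHS}, who found infinitely many orbits for surfaces with exactly two marked points and $n\geq4$; see~\cite{NT} for an algebraic proof.
They asked for which marked surfaces the action is transitive.
Our first result gives the complete answer, and strengthens their conclusion when the boundary is connected.

\begin{theorem}\label{intro1}
Let $(S,M,\nu)$ be a connected graded marked surface with $M\subset\partial S$ and $|M|\geq2$.
\begin{enumerate}
\item The braid group acts transitively on full exceptional sequences in $\mathcal F(S,M,\nu)$ if and only if $|M|\geq3$ or $\chi(S)\geq-1$.
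\item If $|M|=2$, $\partial S$ is connected and $g(S)\geq2$, then there are infinitely many orbits modulo autoequivalences.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:surfaces}.
The case $|M|=2$ of (1) is the theorem of~\cite{CHS}.
For $|M|\geq3$ we combine induction by cutting, as in~\cite{CS}, with a connectivity theorem of Harer.
In the language of~\cite{CHS}, this case says that every mapping class of $S$ is the lift of a braid.
Lifting theorems of that kind were proved by Montesinos and Morton~\cite{MM}; our argument does not use them.

A second question in~\cite{CHS} asks for a counterexample of the form $D^b(X)$ with $X$ smooth and projective.
Nordskova~\cite{No} found one, and Ouchi and Yoshida~\cite{OY} found another.
Both are weak Fano threefolds containing flopping curves, and the orbits exhibited there differ by spherical twists.
A Fano variety has no such autoequivalences.
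To our knowledge, the conjecture has remained open for Fano varieties, for toric varieties, and for the homogeneous varieties with which the subject began.
We show that it fails in all three classes.

\begin{theorem}\label{intro2}
Let $X$ be one of the following complex varieties:
\begin{enumerate}
\item the toric Fano variety $(\mathbb F_1)^v$, where $\mathbb F_1$ is the blow-up of $\PP^2$ in a point;
\item the variety $\Fl_N$ of complete flags in $\CC^N$, where $N\geq2v+1$;
\item the symplectic isotropic Grassmannian $\IGr(k,2l)$, where $k\geq2v+1$ and $l\geq k+v$.
\end{enumerate}
If $v\geq12$, then the full exceptional sequences in $D^b(X)$ form more than one orbit modulo autoequivalences.
There is an absolute constant $v_0$ such that they form infinitely many such orbits if $v\geq v_0$.
\end{theorem}

The varieties in (3) are homogeneous of Picard rank one.
Only this case relies on the preprint~\cite{GN} of Guseva and Novikov.
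If homogeneity is not required, then the dimension can be made small.

\begin{theorem}\label{intro3}
In every dimension $d\geq5$ there is a smooth complex Fano variety whose full exceptional sequences form more than one orbit modulo autoequivalences.
\end{theorem}

Both theorems are proved in Section~\ref{sec:fano}.
We separate orbits by their symmetries, as suggested in~\cite{CHS}.
The use of spherical objects permuted by a symmetry is due to Nordskova, and field automorphisms serve as the symmetries in~\cite{No,OY}.
The blow-up in the proof of Theorem~\ref{intro3} adapts a remark of~\cite{No} about stability conditions.

The new idea behind Theorem~\ref{intro2} is to look for objects which are spherical only in the subcategory generated by part of an exceptional sequence.
Each variety in the theorem has a full exceptional sequence containing a commutative $v$-dimensional cube.
The cube contains the face poset of every simplicial complex on $v$ vertices.
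If the complex is a closed oriented three-manifold, then its rigid local systems are spherical objects of the corresponding subcategory.
Twisting by them produces full exceptional sequences which are not defined over $\Q$.
This also gives the following.

\begin{corollary}\label{intro4}
For $X$ as in Theorem~\ref{intro2} with $v\geq12$, an exceptional object of $D^b(X)$ is not determined up to shift by its class in $K_0(X)$, even among members of full exceptional sequences.
\end{corollary}

We do not settle the conjecture for projective spaces.
This and other remaining cases are listed at the end of the paper.

\section{Exceptional dissections and non-separating arcs}\label{sec:surfaces}

In this section $S$ is a compact connected oriented surface of genus $g$ with non-empty boundary, and $M\subset\partial S$ is a set of $m\geq2$ points meeting every boundary component.
A grading is a line field $\nu$ on $S$, and $\mathcal F(S,M,\nu)$ is the partially wrapped Fukaya category of~\cite{HKK} over an algebraically closed field.
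Theorem~\ref{intro1} follows from Theorem~\ref{known} together with Propositions~\ref{three} and~\ref{two}.

\subsection{Exceptional dissections}

An \emph{exceptional dissection} is a sequence $(a_1,\dots,a_n)$ of embedded arcs with endpoints in $M$ and disjoint interiors, taken up to isotopy, with two properties.
The arcs cut $S$ into polygons with exactly one boundary edge each, and at every marked point they appear counterclockwise in increasing order.
One has $n=m-\chi(S)$.
The generator $\sigma_i\in\mathfrak B_n$ replaces $(a_i,a_{i+1})$ by $(a_{i+1},a_i')$, where $a_i'$ is obtained by concatenating $a_i$ with $a_{i+1}$ at each common endpoint and smoothing.

\begin{theorem}[\cite{CS,CHS}]\label{known}
Exceptional dissections of $(S,M)$ exist.
For every $\nu$ they are in $\mathfrak B_n$-equivariant bijection with full exceptional sequences in $\mathcal F(S,M,\nu)$.
The action is transitive if $g=0$.
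For $m=2$ it is transitive if $n\leq3$ and has infinitely many orbits if $n\geq4$.
\end{theorem}

\subsection{Cutting along an arc}

\begin{definition}
An embedded arc is \emph{good} if it joins two distinct points of $M$ and does not separate $S$.
Two good arcs are \emph{compatible} if they have disjoint interiors, have at most one common endpoint, and their union does not separate $S$.
\end{definition}

Let $S_a$ be the surface obtained by cutting along a good arc $a$.
Each endpoint of $a$ splits into two corners.
We mark the corner which follows $a$ counterclockwise, and keep all other marked points.
The two marked corners lie on different copies of $a$, so the resulting set $M_a$ meets every boundary component.
Thus $(S_a,M_a)$ is a connected marked surface with $|M_a|=m$ and $\chi(S_a)=\chi(S)+1$.

\begin{lemma}\label{cut}
Every good arc $a$ belongs to an exceptional dissection, and any two compatible arcs belong to a common one.
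If the braid group acts transitively for $(S_a,M_a)$, then all exceptional dissections containing $a$ lie in one orbit.
\end{lemma}

\begin{proof}
In a dissection $(a,a_2,\dots,a_n)$ the order condition forces $a_2,\dots,a_n$ to end in $M_a$.
At an unmarked corner, a copy of $a$ merges with a boundary edge of $S$ into one boundary edge of $S_a$.
This gives a bijection between the boundary edges of $S$ and those of $S_a$.
Hence $(a,a_2,\dots,a_n)$ is an exceptional dissection of $(S,M)$ if and only if $(a_2,\dots,a_n)$ is one of $(S_a,M_a)$.
The mutations $\sigma_2,\dots,\sigma_{n-1}$ of the former are the mutations of the latter.
Any member of a dissection can be moved to the front, unchanged, by mutations.
This proves the last assertion, and the first follows from the existence statement in Theorem~\ref{known}.

Let $a,b$ be compatible.
If they share an endpoint, name them so that $b$ follows $a$ there.
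Then $b$ is a good arc of $(S_a,M_a)$, and we apply the first assertion to it.
\end{proof}

\subsection{Three or more marked points}

The third marked point is used only in the next lemma.

\begin{lemma}\label{third}
Suppose $m\geq3$ and $g\geq1$.
Let $a,b$ be good arcs with the same endpoints $x,y$, with disjoint interiors and non-separating union.
Then some good arc is compatible with both.
\end{lemma}

\begin{proof}
Cut $S$ along $a$ and $b$ to obtain a connected surface $S'$.
Call the points over $x$ and $y$ corners, and put $Z=M\setminus\{x,y\}\neq\emptyset$.
Any non-separating arc of $S'$ from $Z$ to a corner has the required property.
Such an arc exists if $S'$ has positive genus.
It also exists if $\partial S'$ is disconnected.
Indeed, every component of $\partial S'$ contains a corner or a point of $Z$, so some corner and some point of $Z$ lie on different components, and an arc joining them does not separate.

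In the remaining case $S'$ is a disk.
Its boundary contains two copies of $a$ and two of $b$, separated by four intervals, some of which may be points.
Since $g\geq1$, the copies occur in the cyclic order $a,b,a,b$.
Choose $z\in Z$, and let $c$ join $z$ to an endpoint of the interval opposite to the one containing $z$.
Each side of $c$ in $S'$ contains one copy of $a$ and one of $b$.
Regluing either arc therefore reconnects the two sides, so neither $a\cup c$ nor $b\cup c$ separates $S$.
\end{proof}

We need the following theorem of Harer~\cite{Ha}, in the form of~\cite[Theorem~4.8]{Wa}.
Let $\Delta_0,\Delta_1\subset\partial S$ be disjoint non-empty finite sets whose union meets $r$ boundary components.
Consider the simplicial complex whose simplices are collections of isotopy classes of arcs from $\Delta_0$ to $\Delta_1$, with disjoint interiors and non-separating union.
Then this complex is $(2g+r-3)$-connected.
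In particular, it is connected if $g\geq1$.

\begin{proposition}\label{three}
If $m\geq3$, then $\mathfrak B_n$ acts transitively on exceptional dissections of $(S,M)$.
\end{proposition}

\begin{proof}
We fix $m$ and use induction on $n$.
By Theorem~\ref{known} we may assume $g\geq1$.
By induction and Lemma~\ref{cut}, the dissections containing a good arc $a$ lie in a well-defined orbit $o(a)$, and $o(a)=o(b)$ for compatible $a,b$.
The arcs of a dissection span $H_1(S,\partial S;\Z/2)\neq0$, so one of them is good.
It therefore suffices to show that $o$ is constant.

By Lemma~\ref{third}, we have $o(a)=o(b)$ whenever the good arcs $a,b$ have disjoint interiors and non-separating union.
Harer's theorem for $\Delta_0=\{x\}$ and $\Delta_1=M\setminus\{x\}$ now shows that $o$ is constant on good arcs ending at a given point $x$.
Since $g\geq1$, any two marked points are joined by a good arc.
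So this constant does not depend on $x$.
\end{proof}

\subsection{Two marked points}

\begin{proposition}\label{two}
Suppose that $m=2$, $\partial S$ is connected and $g\geq2$.
Then, for every $\nu$, the full exceptional sequences in $\mathcal F(S,M,\nu)$ form infinitely many orbits modulo autoequivalences.
\end{proposition}

\begin{proof}
Let $M=\{x,y\}$, and let $\bE=(E_1,\dots,E_n)$ correspond to $\mathbb A=(a_1,\dots,a_n)$.
Every $a_i$ joins $x$ to $y$.
For $i<j$ the space $\Hom^\bullet(E_i,E_j)$ has a basis of two boundary paths, one at $x$ and one at $y$.
Call the absolute difference of their degrees the \emph{gap} of the pair.
Let $d_i$ be the degree at $x$ minus the degree at $y$ for the pair $(E_i,E_{i+1})$.
Degrees add under concatenation, so the gap of $(E_i,E_j)$ is $|d_i+\dots+d_{j-1}|$.
Thus
\[
c(\bE):=\gcd(d_1,\dots,d_{n-1})
\]
is the greatest common divisor of the gaps between any one member of $\bE$ and all the others.
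It is preserved by autoequivalences.
It is also preserved by $\sigma_i$, as one sees by using the member $E_{i+1}$.
Indeed, if $E_i'$ is the mutation of $E_i$, then $\Hom^\bullet(E_{i+1},E_i')$ is dual to $\Hom^\bullet(E_i,E_{i+1})$ up to shift.

The cycles $a_i\cup a_{i+1}$ form a basis of $H_1(S,\Z)$, and $\pm d_i$ is the winding number of $\nu$ along the smoothing of the $i$-th cycle.
Homotopy classes of line fields form a torsor over $H^1(S,\Z)$, and adding a class $u$ to $\nu$ changes $d_i$ by $\pm u(a_i\cup a_{i+1})$.
For $g\geq2$, the mapping class group orbit of a line field is determined by its winding numbers along the boundary, a parity invariant and, when defined, an Arf invariant~\cite[\S1.2]{LP}.
The last two depend only on winding numbers modulo $4$.
Since $\partial S$ is connected, it is null-homologous, so $\nu+4u$ lies in the orbit of $\nu$ for every $u$.

Applying mapping classes to $\mathbb A$, we can therefore replace $(d_i)$ by any vector congruent to it modulo $4$.
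We may assume $(d_i)\neq0$.
Its multiples by $4j+1$, $j\geq0$, then give infinitely many values of $c$.
\end{proof}

\section{Galois actions, cubes, and three-manifolds}\label{sec:cubes}

From now on $X$ is a smooth complex projective variety with a fixed model over $\Q$.
Each $\gamma\in\Gamma:=\Aut(\CC)$ gives a semilinear exact autoequivalence $F\mapsto{}^\gamma F$ of $D^b(X)$.
The word autoequivalence on its own always refers to a $\CC$-linear one.
We call an object \emph{rational} if its isomorphism class is fixed by $\Gamma$, and a sequence rational if its members are.

\begin{definition}
The \emph{degree} of an exceptional sequence $(E_1,\dots,E_n)$ is the index in $\Gamma$ of the subgroup $\{\gamma:{}^\gamma E_i\cong E_i\text{ for all }i\}$.
\end{definition}

\begin{definition}
A \emph{$v$-cube} is a family of objects $E_I$, indexed by the subsets $I\subseteq\{1,\dots,v\}$, such that
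\[
\Hom^\bullet(E_I,E_J)=\begin{cases}\CC\text{ in degree }0&\text{if }I\subseteq J,\\0&\text{otherwise,}\end{cases}
\]
and such that every composition of non-zero morphisms between these objects is non-zero.
We say that $X$ \emph{has a $v$-cube} if the members of some $v$-cube belong, up to shift, to one rational full exceptional sequence in $D^b(X)$.
\end{definition}

The aim of this section is the following result.

\begin{theorem}\label{cubes}
If $X$ has a $v$-cube with $v\geq12$, then $D^b(X)$ has full exceptional sequences of degrees $1$ and $2$.
There is an absolute constant $v_0$ such that, if $v\geq v_0$, then it has one of degree $p-1$ for every prime $p$.
\end{theorem}

\subsection{Rational sequences}

\begin{lemma}\label{replace}
\begin{enumerate}
\item The degree is constant on braid group orbits.
\item Let $\cA$ be generated by a subsequence of a rational full exceptional sequence.
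Then there is a rational sequence $\mathbf Z$ such that $(\mathbf F,\mathbf Z)$ is a full exceptional sequence in $D^b(X)$ for every full exceptional sequence $\mathbf F$ in $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
A mutation is a shifted cone of an evaluation or coevaluation map, so it commutes with $\Gamma$ up to isomorphism.
Since mutations are invertible, (1) follows.
For (2), move the subsequence to the front by mutating the other members, and let $\mathbf Z$ consist of those other members after mutation.
\end{proof}

An object $K\in\cA$ is \emph{$3$-spherical in $\cA$} if $\Hom^\bullet(K,K)=\CC\oplus\CC[-3]$ and the Serre functor of $\cA$ sends $K$ to $K[3]$.
In our applications $\cA$ is the bounded derived category of a smooth projective variety or of a finite-dimensional algebra of finite global dimension.
By Seidel and Thomas~\cite{ST}, there is then an autoequivalence $T_K$ of $\cA$ with triangles
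\begin{equation}\label{twist}
\Hom^\bullet(K,F)\otimes K\longrightarrow F\longrightarrow T_KF.
\end{equation}

\subsection{From three-manifolds to spherical objects}

Let $Y$ be a closed connected oriented three-manifold with a simplicial triangulation, and let $\Delta$ be its poset of non-empty simplices.
A \emph{$\Delta$-module} is a contravariant functor from $\Delta$ to finite-dimensional complex vector spaces.
We write $D^b(\Delta)$ for the bounded derived category of such modules.
The indecomposable projective $P_J$ has value $\CC$ at the simplices $I\subseteq J$, and the indecomposable injective $Q_J$ has value $\CC$ at the simplices $I\supseteq J$.
Their other values are zero.
The Serre functor sends $P_J$ to $Q_J$.

A local system $K$ on $Y$ defines a $\Delta$-module, whose value $K(I)$ is the space of sections over the closed simplex $I$.
We call $K$ \emph{rigid} if it is irreducible and $H^1(Y,\End K)=0$.
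The next proposition is a form of the duality between cellular sheaves and cosheaves, see~\cite{Cu}.
For its counterpart for Lagrangian submanifolds see~\cite{MW}.

\begin{proposition}\label{spherical}
A rigid local system $K$ of rank $r$ is $3$-spherical in $D^b(\Delta)$.
The non-zero cohomology modules of $T_KP_J$ are $H^0=P_J$ and $H^2=K^{\oplus r}$.
\end{proposition}

\begin{proof}
Consider the complex of projectives
\[
C^j=\bigoplus_{\dim J=j}K(J)\otimes P_J,\qquad 0\leq j\leq3,
\]
with the simplicial coboundary as differential.
Its value at $I$ is the cochain complex of $Y$ relative to the complement of the open star of $I$, with coefficients in $K$.
Since $Y$ is a manifold, this has cohomology $K(I)$, in degree $3$.
So the map $C^3\to K$ given by the orientation induces an isomorphism $C^\bullet\cong K[-3]$.

The Serre functor replaces $P_J$ by $Q_J$.
The value of the resulting complex at $I$ is the cochain complex of the closed simplex $I$, so this complex is isomorphic to $K$.
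Hence the Serre functor sends $K$ to $K[3]$.

Next, $\Hom(C^\bullet,K)$ is the chain complex of $Y$ with coefficients in $\End K$.
Therefore
\[
\Hom^i(K,K)=H_{3-i}(Y,\End K)=H^i(Y,\End K).
\]
This is $\CC$ for $i=0$ and zero for $i=1$.
As $\End K$ is self-dual, Poincar\'e duality gives the values for $i=2,3$.
Finally, Serre duality gives $\Hom^\bullet(K,P_J)=K(J)^*[-3]$, and the last assertion follows from~\eqref{twist}.
\end{proof}

The group $\Gamma$ acts on isomorphism classes of local systems through the entries of their monodromy matrices.
To obtain infinitely many braid group orbits we need one manifold on which the $\Gamma$-orbits of rigid local systems have unbounded finite size.

\begin{lemma}\label{nil}
There is a closed connected oriented three-manifold $Y_0$ which, for every odd prime $p$, carries a rigid local system whose $\Gamma$-orbit has $p-1$ elements.
\end{lemma}

\begin{proof}
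Let $Y_0$ be the Seifert manifold over $S^2$ with four exceptional fibres of multiplicity two and fundamental group
\[
\Pi=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=(s_1s_2s_3)^{-2}\rangle .
\]
The element $h=s_1^2$ is central.
The quotient $\Pi/\langle h\rangle$ is $\Z^2\rtimes\{\pm1\}$, where $\Z^2$ is generated by $s_1s_2$ and $s_3s_2$.

Let $\eta$ be a primitive $p$-th root of unity.
On the space with basis $e_j$, $j\in\Z/p$, define
\[
\iota e_j=e_{-j},\qquad ue_j=e_{j+1},\qquad we_j=\eta^{8j}e_j.
\]
Conjugation by $\iota$ inverts $u$ and $w$, and $uwu^{-1}w^{-1}=\eta^{-8}$.
Put
\[
s_1\mapsto\eta u\iota,\qquad s_2\mapsto\eta\iota,\qquad s_3\mapsto\eta w\iota.
\]
Then $s_i^2\mapsto\eta^2$ and $(s_1s_2s_3)^2\mapsto\eta^6(uw\iota)^2=\eta^{-2}$, so this defines a representation $K$ of $\Pi$.
It is irreducible, because the $u^iw^j$ form a basis of the matrix algebra.
It is defined over $\Q(\eta)$, and $h$ acts by $\eta^2$.
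So the stabilizer of $K$ in $\Gamma$ is the stabilizer of $\eta$, which has index $p-1$.

Let $\Pi'\subset\Pi$ be the preimage of $\Z^2$.
The traceless part of $\End K$ is the sum of the lines $\CC u^iw^j$ with $(i,j)\neq(0,0)$, and $\Pi'$ acts on each of them through a non-trivial character of $\Z^2$.
Such a character has no cohomology on $\Z^2$, hence none on the central extension $\Pi'$ by the Hochschild--Serre spectral sequence.
Since $\Pi'$ has finite index in $\Pi$, we obtain $H^1(Y_0,\End K)=H^1(\Pi,\CC)$.
This vanishes because $\Pi$ has finite abelianization.
\end{proof}

\subsection{From cubes to exceptional sequences}

\begin{proof}[Proof of Theorem~\ref{cubes}]
The given sequence has degree $1$.
Choose non-zero morphisms $u_I\colon E_\emptyset\to E_I$.
For $I\subseteq J$ define $e_{JI}\colon E_I\to E_J$ by $e_{JI}u_I=u_J$.
Then $e_{J'J}e_{JI}=e_{J'I}$.

Let $\Delta$ be a triangulation of a closed connected oriented three-manifold $Y$ with vertices in $\{1,\dots,v\}$, and let $\cA$ be generated by the $E_I$ with $I\in\Delta$.
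By tilting~\cite{Bo} there is an equivalence $\cA\cong D^b(\Delta)$ which sends $E_I$ to $P_I$.
The $j$-th cohomology module of $F\in\cA$ is $I\mapsto\Hom^j(E_I,F)$, with structure maps given by the $e_{JI}$.

The subcategory $\cA$ is preserved by $\Gamma$.
Given $\gamma\in\Gamma$, we can scale the isomorphisms ${}^\gamma E_I\cong E_I$ so that they identify ${}^\gamma u_I$ with $u_I$ for all $I$.
They then identify ${}^\gamma e_{JI}$ with $e_{JI}$.
Hence the cohomology modules of ${}^\gamma F$ arise from those of $F$ by applying $\gamma$ to all matrices.
In particular, the action of $\Gamma$ on $\cA$ restricts to its usual action on local systems.

Let $K$ be a rigid local system on $Y$.
By Proposition~\ref{spherical}, the objects $T_KP_J$, $J\in\Delta$, form a full exceptional sequence in $\cA$.
If ${}^\gamma K\cong K$, then $\gamma$ fixes each $T_KP_J$ by~\eqref{twist}.
Conversely, if $\gamma$ fixes $T_KP_J$, then it fixes $H^2(T_KP_J)=K^{\oplus r}$, and hence $K$.
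So Lemma~\ref{replace} gives a full exceptional sequence in $D^b(X)$ whose degree is the size of the $\Gamma$-orbit of $K$.

The lens space $L(3,1)$ has a triangulation with $12$ vertices, due to Brehm; see~\cite{Lu} or~\cite[Example~3.7]{Da}.
Its two non-trivial local systems of rank one are rigid and form a $\Gamma$-orbit.
This proves the first assertion.
For the second, let $v_0$ be the number of vertices in a triangulation of $Y_0$ and apply Lemma~\ref{nil}.
\end{proof}

\section{Applications to Fano varieties}\label{sec:fano}

We give the varieties of Theorem~\ref{intro2} their standard split models over $\Q$.
We show that their autoequivalences preserve the degree, and then construct cubes on them.

\subsection{Autoequivalences}

\begin{lemma}\label{auto}
For $X$ as in Theorem~\ref{intro2}, every autoequivalence of $D^b(X)$ preserves the degree of exceptional sequences.
\end{lemma}

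\begin{proof}
Since $X$ is Fano, its autoequivalences are generated by shifts, twists by line bundles and automorphisms of $X$~\cite{BO}.
All line bundles on $X$ are rational.
The group $\Aut X$ is generated by its identity component $H$ together with automorphisms of the fan~\cite{Co}, respectively of the Dynkin diagram~\cite{De}, and the latter are defined over $\Q$.
So it suffices to recall why $H$ fixes every exceptional object $E$.

The complexes $R\Hom(E,f^*E)$, $f\in H$, are the derived fibres of a perfect complex on $H$.
The fibre at the identity is $\CC$, so this complex is a line bundle near the identity.
A local generator gives a family of morphisms $E\to f^*E$ which is invertible at the identity, hence nearby, since $X$ is proper.
Thus the subgroup $\{f:f^*E\cong E\}$ contains a non-empty open set and equals $H$.
\end{proof}

\subsection{Toric varieties and flag varieties}

\begin{proposition}\label{flag}
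The varieties $(\mathbb F_1)^v$ and $\Fl_N$, $N\geq2v+1$, have a $v$-cube.
\end{proposition}

\begin{proof}
Let $e\subset\mathbb F_1$ be the exceptional curve and $h$ the pullback of a line.
Then $(\cO,\cO(e),\cO(h),\cO(2h))$ is a full exceptional sequence, and $\Hom^\bullet(\cO,\cO(e))=\CC$.
The exterior products of these bundles form a rational full exceptional sequence on $(\mathbb F_1)^v$.
The products of copies of $\cO$ and $\cO(e)$ form a $v$-cube.

On $\Fl_N$ let $F_\bullet$ be the tautological flag and $\cL_j=(F_j/F_{j-1})^*$.
Choosing $F_1,F_2,\dots$ in turn exhibits $\Fl_N$ as a tower of projective bundles.
By Orlov's theorem~\cite{Or}, the bundles $\bigotimes_{j<N}\cL_j^{\lambda_j}$ form a full exceptional sequence when each $\lambda_j$ runs over a fixed interval of $N-j+1$ integers.
Choose these intervals to contain $\{-1,0\}$ for odd $j$ and $\{0,1\}$ for even $j$.
The sequence is rational, and up to shift it contains the objects
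\[
E_I=\Bigl(\bigotimes_{i\in I}\omega_i\Bigr)[\,|I|\,],\qquad\omega_i=\cL_{2i-1}^{-1}\otimes\cL_{2i}.
\]

We compute $\Hom^\bullet(E_I,E_J)$ by Bott's theorem.
Let $\rho=(N-1,\dots,0)$, and let $\lambda$ be the weight of $\bigotimes_{J}\omega_i\otimes\bigotimes_I\omega_i^{-1}$.
If $I\subseteq J$, then $\lambda+\rho$ arises from $\rho$ by $|J\setminus I|$ disjoint adjacent transpositions.
So $\Hom^\bullet(E_I,E_J)=\CC$, in degree zero.
Otherwise let $i$ be the largest element of $I\setminus J$.
The entry of $\lambda+\rho$ in position $2i$ is $\rho_{2i+1}$, and the later entries are a permutation of $\rho_{2i+1},\dots,\rho_N$.
Thus $\lambda+\rho$ has a repeated entry and all cohomology vanishes.

The extension $F_{2i}/F_{2i-2}$ defines a class in $H^1(\omega_i)$.
Consider the subvariety $(\PP^1)^v$ on which only $F_1,F_3,\dots,F_{2v-1}$ vary.
There this class restricts to the class of the Euler sequence of the $i$-th factor.
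By the K\"unneth formula, the product of these classes over any set of indices is non-zero.
Such products therefore span the morphism spaces, and their compositions are non-zero.
\end{proof}

\subsection{Isotropic Grassmannians}

Let $X=\IGr(k,2l)$ with $k\geq2v+1$ and $l\geq k+v$, and let $G=\mathrm{Sp}_{2l}$.
Write $U$ for the tautological bundle and $\cS=U^\perp/U$.
We use the same letters for the corresponding representations of the Levi subgroup $L=\mathrm{GL}_k\times\mathrm{Sp}_{2l-2k}$.
For a partition $\beta$ with at most $l-k$ parts, let $\cS^{\langle\beta\rangle}$ be the irreducible representation of $\mathrm{Sp}_{2l-2k}$ of highest weight $\beta$.
For $\lambda=(a,\beta)$ put
\[
\cU^\lambda=\Sym^aU^*\otimes\cS^{\langle\beta\rangle},\qquad|\lambda|=a+|\beta|,
\]
and let
\[
\mathsf B=\{(a,\beta):0\leq a\leq2l-k-1,\ \ 2\beta_1\leq k-1\}.
\]
Up to a twist by $\cO(1)$, this is the block of index $1$ in the construction of Kuznetsov and Polishchuk~\cite[Theorem~9.2]{KP}.
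We write $\Ext_G$ for morphisms in the equivariant derived category.
In the following statement, fullness in (3) is the main result of~\cite{GN}, and the rest is contained in~\cite{KP}.

\begin{theorem}[Kuznetsov--Polishchuk, Guseva--Novikov]\label{KP}
\leavevmode
\begin{enumerate}
\item The bundles $\cU^\lambda$, $\lambda\in\mathsf B$, suitably ordered, form an exceptional sequence in the equivariant derived category.
The subcategory $\cD$ which they generate has a dual full exceptional sequence $(\cE^\lambda)$, with $\Ext_G^\bullet(\cE^\lambda,\cU^\mu)=\CC$ for $\lambda=\mu$ and zero otherwise.
\item For $\lambda,\mu\in\mathsf B$, composition gives an isomorphism
\[
\bigoplus_{\kappa\in\mathsf B}\Ext_G^\bullet(\cU^\lambda,\cU^\kappa)\otimes\Hom(\cU^\kappa,\cU^\mu)\longrightarrow\Ext^\bullet(\cU^\lambda,\cU^\mu).
\]
\item The $\cE^\lambda$ form part of a full exceptional sequence in $D^b(X)$.
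Its other members arise in the same way from other sets of irreducible equivariant bundles.
\end{enumerate}
\end{theorem}

Irreducible equivariant bundles are defined over $\Q$.
So every object obtained from them by equivariant mutations is rational, and in particular the sequence in (3) is rational.

We first construct a cube in $\cD$.
Let $\delta=(v-1,\dots,1,0)$, and let $1_I$ be the indicator vector of $I\subseteq\{1,\dots,v\}$.
By our assumptions on $k$ and $l$, the weights
\[
\lambda_I=(v-|I|,\ \delta+1_I)
\]
belong to $\mathsf B$.
They all satisfy $|\lambda_I|=s$, where $s:=v+|\delta|$.

\begin{lemma}\label{equivariant}
If $\Ext_G^\bullet(\cU^\lambda,\cU^\mu)\neq0$, then $|\mu|\leq|\lambda|$.
The objects $\cU^{\lambda_I}[\,|I|\,]$ form a $v$-cube in $\cD$.
\end{lemma}

\begin{proof}
The nilradical of the parabolic subalgebra is $\mathfrak n=(U\otimes\cS)\oplus\Sym^2U$.
The equivariant Ext groups are computed by the Chevalley--Eilenberg complex
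\[
\Hom_L(\Lambda^\bullet\mathfrak n\otimes\cU^\lambda,\cU^\mu),
\]
and the Yoneda product comes from composition and the exterior product.
Let $\lambda=(a,\beta)$ and $\mu=(a',\beta')$.
A non-zero cochain with $p$ arguments in $U\otimes\cS$ and $q$ arguments in $\Sym^2U$ forces $a'=a-p-2q$ and $|\beta'|\leq|\beta|+p$.
This proves the first assertion.

If $|\lambda|=|\mu|$, then $q=0$ and the complex is concentrated in degree $p=a-a'=|\beta'|-|\beta|$.
Up to a scalar, the only equivariant map $U^{\otimes p}\otimes\Sym^aU^*\to\Sym^{a-p}U^*$ is iterated contraction, which is non-zero and symmetric in the $p$ factors.
Hence
\begin{equation}\label{pieri}
\Ext_G^p(\cU^\lambda,\cU^\mu)=\Hom_{\mathrm{Sp}}(\cS^{\langle\beta\rangle}\otimes\Lambda^p\cS,\cS^{\langle\beta'\rangle})=\Hom_{\mathrm{GL}(R)}(\Sigma^\beta R\otimes\Lambda^pR,\Sigma^{\beta'}R).
\end{equation}
Here $\cS=R\oplus R^*$ is a Lagrangian splitting and $\Sigma^\beta$ is the Schur functor.
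The second identification is restriction to the part of highest degree for the centre of $\mathrm{GL}(R)$.
It is bijective because that part of $\cS^{\langle\beta\rangle}$ is $\Sigma^\beta R$, in degree $|\beta|$.
Both identifications respect products up to non-zero scalars.
For $\lambda=\lambda_I$ and $\mu=\lambda_J$, Pieri's rule shows that~\eqref{pieri} is one-dimensional if $I\subseteq J$ and zero otherwise.

It remains to check compositions.
What we need is a case of Olver's lemma on Pieri maps~\cite{Ol}, and we include a proof.
Each ordering of $J\setminus I$ gives a map $\Sigma^\beta R\otimes R^{\otimes p}\to\Sigma^{\beta'}R$ which adds one box at a time, and these maps span all equivariant maps.
Their restrictions to $\Lambda^pR$ are the products of classes of degree one along the maximal chains from $I$ to $J$.
So at least one such product is non-zero.

Suppose $p=2$, and let $f$ add a box of content $c$ and then a box of content $c'$.
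Number the factors of $\Sigma^\beta R\otimes R\otimes R$ by $0,1,2$.
Let $\Omega_{ij}$ be the action of the Casimir tensor of $\mathfrak{gl}(R)$ on the factors $i,j$, so that $\tau=\Omega_{12}$ is the flip.
Then
\[
f\Omega_{01}=cf,\qquad f(\Omega_{02}+\tau)=c'f,\qquad\Omega_{02}=\tau\Omega_{01}\tau.
\]
If $f$ vanished on $\Sigma^\beta R\otimes\Lambda^2R$, then $f\tau=f$, and hence $c'=c+1$.
But the box added to row $i$ of $\delta$ has content $v-2i+1$, so $c'-c$ is even.
Thus both products are non-zero when $p=2$.
For general $p$, any two orderings are related by adjacent transpositions, so the corresponding products agree up to a non-zero scalar.
Therefore all of them are non-zero.
\end{proof}

\begin{proposition}\label{IG}
The variety $\IGr(k,2l)$ has a $v$-cube if $k\geq2v+1$ and $l\geq k+v$.
\end{proposition}

\begin{proof}
Let $\cD_>,\cD_=,\cD_<$ be generated by the $\cU^\lambda$, $\lambda\in\mathsf B$, with $|\lambda|$ greater than, equal to and less than $s$, respectively.
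By Lemma~\ref{equivariant} there are semiorthogonal decompositions
\[
\cD=\langle\cD_>,\cD_=,\cD_<\rangle=\langle\cD_>,\cD_<,\cD'\rangle,
\]
where $\cD'\cong\cD_=$ is the right mutation of $\cD_=$ through $\cD_<$.
The category $\cD'$ is contained in $\langle\cD_=,\cD_<\rangle$.
It consists of the objects with no morphisms to shifts of the $\cU^\mu$ with $|\mu|\neq s$, so it is generated by the $\cE^\lambda$ with $|\lambda|=s$.

We claim that the forgetful functor $\cD'\to D^b(X)$ is fully faithful.
Both sides of Theorem~\ref{KP}(2) are cohomological functors of the first argument, so we may replace $\cU^\lambda$ there by $\cE^\lambda$.
This gives $\Ext^\bullet(\cE^\lambda,\cU^\mu)=\Hom(\cU^\lambda,\cU^\mu)$.
It therefore suffices to show that, for $|\mu|\leq|\lambda|$, the last space is $\CC$ if $\lambda=\mu$ and zero otherwise.

Write $\lambda=(a,\beta)$ and $\mu=(a',\beta')$.
The irreducible summands of $(\cU^\lambda)^*\otimes\cU^\mu$ have highest weights
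\[
(a'-j,0,\dots,0,j-a\,;\,\alpha),\qquad0\leq j\leq\min(a,a'),
\]
where $\cS^{\langle\alpha\rangle}$ runs over the summands of $\cS^{\langle\beta\rangle}\otimes\cS^{\langle\beta'\rangle}$.
By the Borel--Weil theorem, such a summand has sections only if $j-a\geq\alpha_1$.
This forces $j=a\leq a'$ and $\alpha=0$, so $\beta=\beta'$.
If $|\mu|\leq|\lambda|$, we obtain $\lambda=\mu$, and the only contribution is the single summand $\cO$.
The claim follows.

The image $\cA$ of $\cD'$ is generated by a subsequence of the rational full exceptional sequence of Theorem~\ref{KP}(3).
Under $\cD_=\cong\cD'\cong\cA$, the $\cU^\lambda$ with $|\lambda|=s$ become a rational full exceptional sequence in $\cA$.
It contains a $v$-cube by Lemma~\ref{equivariant}, and we conclude by Lemma~\ref{replace}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2} and Corollary~\ref{intro4}]
By Propositions~\ref{flag} and~\ref{IG}, Theorem~\ref{cubes} applies to $X$.
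By Lemmas~\ref{replace} and~\ref{auto}, sequences of different degrees lie in different orbits modulo autoequivalences.
This proves the theorem.

A sequence of degree $2$ has a member $E$ with ${}^\gamma E\not\cong E$ for some $\gamma$.
These two objects have cohomology sheaves in the same degrees, so they are not shifts of each other.
They have the same class, since $K_0(X)$ has a basis of rational objects.
\end{proof}

\subsection{Fano varieties of dimension at least five}

\begin{proof}[Proof of Theorem~\ref{intro3}]
Let $V=\PP^2\times\PP^1\times\PP^2$, with coordinates $x,t,y$, and let $A(x_0,x_1,x_2)=(x_1,x_2,x_0)$.
Let $C\subset\PP^2$ be the conic $x_0x_2+x_1^2=0$, and put
\[
W=\{(x,t,y)\in V:\ x\in C,\ \ y^{T}(t_0A-t_1)x=0\}.
\]
The eigenvectors $(1,\theta,\theta^2)$ of $A$, where $\theta^3=1$, do not lie on $C$.
Hence $W$ is a $\PP^1$-bundle over $C\times\PP^1$.
It has a full exceptional sequence $\mathbf L$ of line bundles containing $\cO_W$.

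Let $y_\theta$ be a left eigenvector of $A$ with eigenvalue $\theta$, and let
\[
\ell_\theta=C\times\{(1:\theta)\}\times\{y_\theta\}\subset W.
\]
Along $\ell_\theta$, the derivatives of $y^T(t_0A-t_1)x$ in the directions of $t$ and $y$ span the three linear forms $y_{\theta'}^Tx$, $\theta'^3=1$.
So the normal bundle of $\ell_\theta\cong\PP^1$ in $W$ is the kernel of the evaluation map $H^0(\cO(2))\otimes\cO\to\cO(2)$, which is $\cO(-1)^{\oplus2}$.
Therefore $K=\cO_{\ell_\theta}$ is $3$-spherical in $D^b(W)$~\cite{ST}.
Serre duality gives $\Hom^\bullet(K,\cO_W)=\CC[-3]$, so the second cohomology sheaf of $T_K\cO_W$ is $K$.
Take $\theta\neq1$.
Then complex conjugation moves $\ell_\theta$, and $T_K\mathbf L$ is not rational.

Let $X_5$ be the blow-up of $V$ along $W$, with exceptional divisor $D_5$.
The ideal of $W$ becomes globally generated after twisting by $\cO(2,1,1)$.
So $\cO(2,1,1)(-D_5)$ is globally generated and very ample over $V$.
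The anticanonical bundle $\cO(3,2,3)(-D_5)$ is its product with the pullback of the ample bundle $\cO(1,1,2)$, and is therefore ample.
Thus $X=X_5\times\PP^{d-5}$ is Fano.
Put $D=D_5\times\PP^{d-5}$.

Orlov's blow-up formula~\cite{Or} and Beilinson's sequences turn $\mathbf L$ and $T_K\mathbf L$ into full exceptional sequences $\bE$ and $\mathbf F$ on $X$.
The embeddings of $D^b(W)$ used here are fully faithful and defined over $\Q$, so $\mathbf F$ is not rational.
The members of $\bE$ are line bundles on $X$ and line bundles on $D$.
By~\cite{BO}, any autoequivalence $\Phi$ sends them to shifts of line bundles on $X$ and on $D'=f(D)$, for some $f\in\Aut X$.

All line bundles on $X$ are rational.
The divisor $D'$ is the only effective divisor in its class, so it is preserved by $\Gamma$.
The group $\Pic D'$ is torsion-free and contains the image of $\Pic X$ with finite index, because this is true for $D$.
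So $\Gamma$ acts trivially on $\Pic D'$, and $\Phi(\bE)$ is rational.
By Lemma~\ref{replace}, it is not in the braid group orbit of $\mathbf F$.
\end{proof}

Our constructions give no cubes on projective spaces or ordinary Grassmannians.
For $\PP^4$ and $\PP^6$, Eliseev~\cite{El} has shown that transitivity fails for numerical exceptional bases of $K_0$, but this does not decide the question for exceptional sequences.

\begin{question}
Does Conjecture~\ref{conj} hold for all projective spaces?
\end{question}

The smallest cases are also not covered by the results above.

\begin{question}
Does Conjecture~\ref{conj} hold for Fano varieties of dimensions three and four, for all smooth projective surfaces, or for all full exceptional sequences of length three?
\end{question}

\end{document}
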